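\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LieG}{\mathfrak{g}}
\newcommand{\LieA}{\mathfrak{a}}
\newcommand{\LieL}{\mathfrak{l}}
\newcommand{\LieQ}{\mathfrak{q}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Quantum limits in type $G_2$]{A Haar component for quantum limits on compact locally symmetric spaces of type $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
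Let $G$ be the split real Lie group of type $G_2$ and $\Gamma<G$ be a cocompact lattice. We prove that every quantum limit of joint eigenfunctions on $\Gamma\backslash G/K$ in a regular direction dominates a positive multiple of the volume, and so has full support. The multiple is an absolute constant, no Hecke operators are used, and the result extends to irreducible lattices in products. The obstacle comes from compact orbits of $\SL_3(\R)$, which have more than half of the maximal entropy and whose normal directions are never the fastest ones. The key step is an uncertainty principle which detects the direction of the displacement from such an orbit.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $G$ be the connected center-free split real Lie group of type $G_2$, with Iwasawa decomposition $G=NAK$. Let $G'$ be a connected linear semisimple Lie group, possibly trivial. Let $\Gamma<G\times G'$ be a cocompact lattice whose projection to $G'$ is dense, and let $\mm$ be the Haar probability measure on $X=\Gamma\backslash(G\times G')$. A \emph{joint eigenfunction} is a $K$-invariant $\psi\in L^2(X)$ which is an eigenfunction of all invariant differential operators of $G/K$. Its eigenvalues are encoded by a spectral parameter $\lambda\in\LieA_{\mathbb C}^*$, normalized so that tempered parameters are real. A sequence $\psi_j$ of joint eigenfunctions of norm $1$ is \emph{regular} if $|\lambda_j|\to\infty$ and $\lambda_j/|\lambda_j|$ converges to an element of $\LieA^*$ which lies on no wall. When $G'$ is trivial, the weak-$*$ limits of the measures $|\psi_j|^2\,d\mm$ are the non-degenerate \emph{quantum limits} on the locally symmetric space $\Gamma\backslash G/K$. The higher rank form of the quantum unique ergodicity problem of Rudnick--Sarnak \cite{RS94} asks whether the volume is the only such limit (see \cite{SV07}). For eigenfunctions of the Hecke operators, there are positive answers on several families of spaces (see for example \cite{Lin06,SV16}).

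In this paper, we make \emph{no assumption involving Hecke operators}. In this generality, the known restrictions in negative curvature include the entropy bounds of Anantharaman and Anantharaman--Nonnenmacher \cite{Ana08,AN07} and the full support theorem of Dyatlov--Jin for hyperbolic surfaces \cite{DJ18}. The work closest to ours is that of Anantharaman--Silberman \cite{AS13}. Combining an entropy bound in higher rank with measure rigidity, they showed that non-degenerate quantum limits have a Haar component for all cocompact lattices in $\SL_3(\R)$, and for the lattices in $\SL_n(\R)$, $n\ge3$, which come from division algebras over $\mathbb Q$. They point out that the method stops when large subgroups have closed orbits. Closed orbits which contain the fastest directions are also the obstruction to full support in the work of Athreya--Dyatlov--Miller on complex hyperbolic manifolds \cite{ADM24}.

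Both difficulties occur in type $G_2$. The long roots generate a subgroup $L\cong\SL_3(\R)$. For every element of $A$, the homogeneous measure on a compact $L$-orbit has at least $3/5$ of the maximal entropy. Even the half-entropy bound stated as a conjecture in \cite{AS13} is thus consistent with a quantum limit carried by compact $L$-orbits. Moreover, the directions normal to such an orbit correspond to the short roots, whose expansion rate is never more than $2/3$ of the largest one. We prove that a Haar component is nevertheless always present.

\begin{theorem}\label{thm:Main}
There exists an absolute constant $c>0$ such that for all $G'$ and $\Gamma$ as above, all regular sequences $\psi_j$, and all nonnegative $f\in C(X)$, we have
\[
\liminf_{j\to\infty}\int_X f|\psi_j|^2\,d\mm\ \ge\ c\int_X f\,d\mm .
\]
\end{theorem}

Nothing is assumed about the behavior of $\psi_j$ along $G'$. Thus the theorem covers every compact irreducible locally symmetric space of noncompact type which has $G/K$ as a local factor. The constant we obtain is small, and we do not prove quantum unique ergodicity. Arguing by contradiction and passing to a subsequence, we get the following consequence.

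\begin{theorem}\label{thm:OpenSets}
Let $\Gamma<G$ be a cocompact lattice and $Y=\Gamma\backslash G/K$. Let $\mathcal C\subset\LieA^*$ be a closed cone meeting the walls only at $0$, and $O\subset Y$ be a nonempty open set. Then all joint eigenfunctions with $\Re\lambda\in\mathcal C$ and $|\lambda|$ sufficiently large satisfy
\[
\int_O|\psi|^2\,d\vol\ \ge\ \frac c2\cdot\frac{\vol(O)}{\vol(Y)}\int_Y|\psi|^2\,d\vol .
\]
\end{theorem}

\subsection{Outline of the proof of Theorem \ref{thm:Main}}
Let $h=|\lambda_j|^{-1}$. We replace $\psi_j$ by a wave packet $v_j$ of width $h^{1/2}$ in the same representation. The measures $|v_j|^2\,d\mm$ converge to an $A$-invariant lift $\mu$ of the quantum limit. They are almost $A$-invariant at every scale larger than $h^{1/2}$, and this is what allows us to see more than $\mu$ itself. The construction is a variant of the representation theoretic lift \cite{Zel87,SV07} and of the localized vectors of Nelson--Venkatesh \cite{NV21}.

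Let $\gamma$ be a long root. Roughly speaking, a \emph{$\gamma$-marker} selects a part of the mass which sits at isolated points of the orbits of the root subgroup $U_\gamma$. We prove that the masses selected by $\gamma$-markers and by $(-\gamma)$-markers add up to at most $1$. This is an uncertainty principle at the Ehrenfest time, in the spirit of \cite{FN04,AN07}. The idea of applying it only along the fastest direction is due to Dyatlov--J\'ez\'equel \cite{DJ24} (see also \cite{ADM24}). It follows that, on average, a point is marked by at most three of the six long roots.

By the theorems of Einsiedler--Katok and Ratner, an ergodic component of $\mu$ other than $\mm$ is either marked by four long roots, or carried by a compact $L$-orbit (we take $G'$ trivial in this outline). The second kind shows no marks at the level of $\mu$. Before passing to the limit, however, a point has a small normal displacement $w$ from the orbit. The group $U_\gamma$ shears the slow coordinates of $w$ in pairs, $(w_\beta,w_{\beta-\gamma})\mapsto(w_\beta\pm sw_{\beta-\gamma},w_{\beta-\gamma})$, and almost invariance under $A$ forces $w_\beta/w_{\beta-\gamma}$ to tend to $0$ or $\infty$. This produces a marker for $\gamma$ or for $-\gamma$, provided that $w$ is not too small. We treat very small $w$ by a separate non-concentration estimate, which shows that mass there creates a Haar component at another time.

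If the Haar component is negligible, almost every point therefore has exactly three marks, and the uncertainty principle is almost an equality. In that case the marking by $\gamma$ must be almost invariant under long translations in $\ker\gamma$. But an $A$-orbit leaves a neighborhood of the $L$-orbit across lines parallel to the kernels of \emph{short} roots, which are transverse to $\ker\gamma$, and the marking has to change near these lines. A maximal inequality turns this into a contradiction.

\subsection{Organization of the paper}
The background is collected in \S\ref{sec:Prelim}. In \S\ref{sec:Packets} we introduce the wave packets and reduce Theorem \ref{thm:Main} to a statement about $\mu$. The two main ingredients, the uncertainty principle and non-concentration, are proved in \S\S\ref{sec:UP} and \ref{sec:NC}. In \S\S\ref{sec:Markers} and \ref{sec:Proof}, we construct the markers and count them.

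\section{Preliminaries}\label{sec:Prelim}

\subsection{Lie theory}
Let $\Phi\subset\LieA^*$ be the root system. Its short roots are $\beta_k$ and $\beta_{-k}=-\beta_k$ for $k\in\{1,2,3\}$, where $\beta_1+\beta_2+\beta_3=0$. Its long roots are $\gamma_{kl}=\beta_k-\beta_l$ for distinct $k,l\in\{1,2,3\}$. The Weyl group is generated by the permutations of the indices and by $-1$. Our labeling is unrelated to the choice of positive roots, so we are free to change it by the Weyl group.

Fix a Chevalley basis $\{E_\alpha\}$, with $[E_\alpha,E_{-\alpha}]=H_\alpha$ the coroot and $E_\alpha-E_{-\alpha}\in\mathfrak k$. Let $U_\alpha=\exp(\R E_\alpha)$ and $\|H\|=\max_{\alpha\in\Phi}|\alpha(H)|$ for $H\in\LieA$. For long $\gamma$, we have
\begin{equation}\label{eq:Grading}
|\alpha(H_\gamma)|\le1\qquad\text{for all }\alpha\in\Phi\setminus\{\pm\gamma\}.
\end{equation}
Write $\LieG=\LieL\oplus\LieQ$, where $\LieL$ is spanned by $\LieA$ and the long root vectors, and $\LieQ$ by the short root vectors. Then $\LieL$ is a maximal subalgebra, the corresponding subgroup $L$ has finite index in its normalizer, and $\LieQ$ is $\Ad_L$-invariant.

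We view $\LieG$ as vector fields on $X$, acting by right translation. All test functions are bounded, Borel, and Lipschitz along $G$-orbits, and $\|E_\alpha f\|$ denotes the Lipschitz constant of $f$ along the flow of $E_\alpha$. For $H\in\LieA$, put $f^H(x)=f(x\exp(-H))$. Then
\begin{equation}\label{eq:Derivative}
E_\alpha(f^H)=e^{\alpha(H)}(E_\alpha f)^H .
\end{equation}

\subsection{Invariant measures}
For an $A$-invariant ergodic probability measure $\nu$ on $X$, let $S(\nu)$ be the set of roots $\alpha$ for which the leafwise measures of $\nu$ along $U_\alpha$ are nontrivial. We use the high entropy theorem and the entropy formula of Einsiedler--Katok \cite{EK03,EK05}; see also \cite[\S\S7--9]{EL10}.

\begin{theorem}\label{thm:EK}
Let $\nu$ be an $A$-invariant ergodic probability measure on $X$.
\begin{enumerate}
\item If $\alpha,\alpha'\in S(\nu)$ and $\alpha+\alpha'\in\Phi$, then $\nu$ is $U_{\alpha+\alpha'}$-invariant. In particular, $\alpha+\alpha'\in S(\nu)$.
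\item There are $s_\alpha>0$ such that the entropy of $\exp(H)$ with respect to $\nu$ equals $\sum_{\alpha\in S(\nu)}s_\alpha\max(-\alpha(H),0)$ for all $H\in\LieA$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:Dichotomy}
Either $\nu$ is $L$-invariant, or $S(\nu)$ omits at least four long roots. If $S(\nu)$ contains $-\gamma_{12}$ and $\beta_2$, then $\nu=\mm$.
\end{lemma}

\begin{proof}
Let $S=S(\nu)$. We first show that $S=-S$. An element and its inverse have the same entropy, so $\sum s_\alpha\alpha=0$. Hence there is such a relation with positive integer coefficients. It suffices to show, by induction on the size, that $-\alpha\in S$ for every member $\alpha$ of a finite family in $S$ with sum zero. Some member $\alpha'$ has negative inner product with $\alpha$. Unless $\alpha'=-\alpha$, we may replace these two members by $\alpha+\alpha'\in S$. Then $-(\alpha+\alpha')\in S$, and adding $\alpha'$ gives $-\alpha\in S$.

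If $S$ contains two nonproportional long roots, it now contains all of them. Each long root is a sum of two others, so $\nu$ is $L$-invariant. Finally, $\{\gamma_{12},\beta_2\}$ is a base of $\Phi$. Under the last hypothesis, we thus have $S=\Phi$, and $\nu$ is $G$-invariant. As $\Gamma$ projects densely to $G'$, this forces $\nu=\mm$.
\end{proof}

\subsection{Normal coordinates}
For $w=\sum w_\beta E_\beta\in\LieQ$, let $|w|=\max|w_\beta|$, and abbreviate $w_k=w_{\beta_k}$.

\begin{lemma}\label{lem:Tube}
Let $\eta>0$, and let $\nu$ be a finite measure which is an integral of $L$-invariant ergodic probability measures different from $\mm$. There exist a compact $L$-invariant set $Z\subset X$, a Borel set $Z^\circ\subset Z$ with $\nu(X\setminus Z^\circ)<\eta$, and $d_0\in(0,1)$ such that
\begin{enumerate}
\item $(z,w)\mapsto z\exp(w)$ is injective on $Z\times\{|w|\le2d_0\}$;
\item $Z^\circ\exp\{|w|<d\}$ is open for all $0<d\le d_0$.
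\end{enumerate}
\end{lemma}

\begin{proof}
By Ratner's theorem \cite{Rat91} (see also \cite[\S2]{MS95}), every $L$-invariant ergodic probability measure is the homogeneous measure on a compact orbit $\Gamma Jg$. Here $J$ belongs to a fixed countable family of closed connected subgroups, and $L\subset g^{-1}Jg$. If the measure is not $\mm$, the Lie algebra of $g^{-1}Jg$ meets $\LieG$ in $\LieL$. Its projection to $\LieG$ then normalizes $\LieL$, so $g^{-1}Jg=L\times L'$ with $L'<G'$. Given $J$, this leaves finitely many possibilities for the $G$-component of $g$ modulo $L$. Hence $\nu$ is carried by $\bigcup_iZ_iG'$ for countably many compact orbits $Z_i$ of groups $L\times L_i'$.

Take $Z=\bigcup_{i\le n}Z_i\overline\Omega$ and $Z^\circ=\bigcup_{i\le n}Z_i\Omega$, where $n$ and the relatively compact open set $\Omega\subset G'$ are large. Near any of its points, the preimage of $Z$ in $G\times G'$ lies in finitely many cosets of $L\times G'$, and hence in a single one. Both assertions now follow from compactness, because $(l,w)\mapsto l\exp(w)$ is a local diffeomorphism $L\times\LieQ\to G$ at $(e,0)$.
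\end{proof}

Given such a set $Z$, we regard $w$ as a function on $Z\exp\{|w|\le2d_0\}$. Conditions on $w$ define subsets of this tube, and functions of $w$ with small support are extended by zero to $X$. For $l\in L$, we have $w(xl)=\Ad_{l^{-1}}w(x)$ whenever the right hand side has norm at most $2d_0$. Under the same proviso,
\begin{equation}\label{eq:wFlow}
w_\beta^H=e^{\beta(H)}w_\beta\qquad\text{for }H\in\LieA .
\end{equation}
For long $\gamma$ and short $\alpha,\beta$, we also get
\begin{equation}\label{eq:wDerivative}
E_\gamma w_\beta=\begin{cases}\pm w_{\beta-\gamma},&\beta(H_\gamma)=1\\0,&\text{otherwise,}\end{cases}
\qquad\quad E_\alpha w_\beta=\one_{\alpha=\beta}+O(|w|).
\end{equation}
The Killing form on $\LieQ$ is a multiple of $\sum_kw_kw_{-k}$. Therefore
\begin{equation}\label{eq:Killing}
E_\gamma(w_1w_{-1}+w_2w_{-2}+w_3w_{-3})=0\qquad\text{for long }\gamma.
\end{equation}

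\subsection{Sequences}
Fix a regular sequence $\psi_j$ and a nonprincipal ultrafilter on $\mathbb N$. All limits in $j$, and the symbols $o$ and $O$, refer to this ultrafilter. We usually suppress the index $j$, and write
\[
h=|\lambda_j|^{-1},\qquad T=\log(1/h).
\]
Suppose that for every $n$, some statement holds for all $j$ in a member of the ultrafilter. Then it also holds with $n=n_j$, for $j$ in a member of the ultrafilter, if $n_j\to\infty$ slowly enough. We refer to this as \emph{letting $n\to\infty$ slowly}. We fix a smooth function $\kappa:\R\to[0,1]$ which equals $1$ on $[-1,1]$ and is supported in $(-2,2)$.

\section{Wave packets, their limit measure, and the proof of Theorem \ref{thm:Main}}\label{sec:Packets}

\subsection{Wave packets}
For large $j$, the parameter $\lambda$ is real \cite{SV07}. Indeed, unitarity implies that $\overline\lambda$ is a Weyl conjugate of $\lambda$, and $\Re\lambda$ is regular. The $G$-representation generated by $\psi$ is then the spherical principal series $\pi_\lambda$, which is irreducible \cite{Kos69}. Let $M=Z_K(A)$ and let $\rho$ be half the sum of the positive roots. We realize $\pi_\lambda$ by right translation on functions satisfying
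\[
F(\bar nm\exp(H)g)=e^{(i\lambda-\rho)(H)}F(g)\qquad(\bar n\in\overline N,\ m\in M,\ H\in\LieA).
\]
Restricting to $N$ and using the coordinates $n=\exp\bigl(\sum_{\alpha>0}y_\alpha E_\alpha\bigr)$, we get an isometric intertwiner $\iota:L^2(\R^6)\to L^2(X)$.

\begin{definition}[Width]
A \emph{width} is a family $\epsilon=(\epsilon_\alpha)_{\alpha\in\Phi}$ of positive numbers, depending on $j$, with $\epsilon_\alpha\epsilon_{-\alpha}=h$. Put
\[
\theta(\epsilon)=h^{-1}\max\{\epsilon_\alpha\epsilon_{\alpha'}\epsilon_{\alpha''}:\alpha+\alpha'+\alpha''=0\}.
\]
The width is \emph{admissible} if $\log\epsilon_\alpha=O(T)$ for all $\alpha$ and $\theta(\epsilon)=O(h^a)$ for some $a>0$. A bounded sequence of functions $f$ is \emph{resolved at $\epsilon$} if $\epsilon_\alpha\|E_\alpha f\|\to0$ for all $\alpha$. We say simply \emph{resolved} for the width $\epsilon^0$ given by $\epsilon^0_\alpha=h^{1/2}$.
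\end{definition}

Comparing a triple with its negative shows that $\theta(\epsilon)\ge h^{1/2}$. For a \emph{profile} $F\in C_{\mathrm c}^\infty(\R^6)$, independent of $j$, define the wave packet
\[
v_F=v_F^\epsilon=\iota\Bigl(\prod_{\alpha>0}\epsilon_\alpha^{-1/2}\cdot F\bigl((y_\alpha/\epsilon_\alpha)_{\alpha>0}\bigr)\Bigr).
\]
Let $V_\alpha(s)$ be the operator of right translation by $\exp(s\epsilon_\alpha E_\alpha)$ on $L^2(X)$. The numbers $\xi_\alpha=h\lambda(H_\alpha)$ have nonzero limits. For $\alpha>0$, put $D_\alpha=\partial/\partial y_\alpha$ and $D_{-\alpha}=i\xi_\alpha y_\alpha$. Then $[D_\alpha,D_{-\alpha}]=i\xi_\alpha$ for all $\alpha\in\Phi$, and the other pairs commute.

\begin{lemma}\label{lem:Heisenberg}
Let $\epsilon$ be admissible. Then $\epsilon_\alpha E_\alpha v_F=v_{D_\alpha F+\mathcal R_\alpha F}$, where $\mathcal R_\alpha$ is a first order operator whose coefficients are polynomials of bounded degree and size $O(\theta(\epsilon))$. Consequently, $V_\alpha(s)v_F=v_{\exp(sD_\alpha)F}+o(1)$ in $L^2(X)$ for all $s\in\R$.
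\end{lemma}

\begin{proof}
Write $\theta=\theta(\epsilon)\le1$. We claim that a family of $k\ge3$ roots with sum zero has product of widths at most $\theta h$. For $k=3$ this is the definition. For $k\ge4$, pick two members with negative inner product. If they are opposite, remove them; by induction, the whole product is at most $h^2$. Otherwise replace them by their sum, and use $\epsilon_\alpha\epsilon_{\alpha'}\le\theta\epsilon_{\alpha+\alpha'}$.

At the point $n$, the operator $\pi_\lambda(E_\alpha)$ is the sum of $i\lambda-\rho$ evaluated on the $\LieA$-component of $\Ad_nE_\alpha$, and the right invariant vector field given by its $\mathfrak n$-component. By homogeneity under $A$, it is a finite sum of terms of two kinds. The first are $O(1)y_{\alpha_1}\cdots y_{\alpha_k}\partial/\partial y_{\alpha'}$ with $\alpha+\sum\alpha_i=\alpha'$. The second are $O(h^{-1})y_{\alpha_1}\cdots y_{\alpha_k}$ with $\alpha+\sum\alpha_i=0$. Rescale and multiply by $\epsilon_\alpha$, recalling that $\epsilon_{\alpha'}^{-1}=\epsilon_{-\alpha'}/h$. By the claim, all terms whose relation involves at least three roots become $O(\theta)$. The one remaining term is $\partial/\partial y_\alpha$ if $\alpha>0$, and $(i\lambda-\rho)(H_{-\alpha})y_{-\alpha}$ if $\alpha<0$. It becomes $D_\alpha$, up to a coefficient $O(h)$. The last assertion follows from Duhamel's formula.
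\end{proof}

\begin{lemma}\label{lem:Schur}
Let $\epsilon$ be admissible. Let $\mathcal A$ be a bounded sequence of operators on $L^2(X)$ with $\|[\mathcal A,V_\alpha(s)]v_F\|\to0$ for all $\alpha$, $s$, and $F$. Then $\lim\langle\mathcal Av_F,v_F\rangle$ is the same for all profiles $F$ of norm $1$. This applies to multiplication by a function resolved at $\epsilon$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Heisenberg}, the bounded form $\lim\langle\mathcal Av_F,v_{F'}\rangle$ on $L^2(\R^6)$ is invariant under translations and modulations. These act irreducibly, so Schur's lemma applies.
\end{proof}

\subsection{The limit measure}
Fix a profile $F_0$ of norm $1$. For a bounded sequence of Borel functions, define
\[
\pp_\epsilon(f)=\lim\int_Xf|v^\epsilon_{F_0}|^2\,d\mm,\qquad\pp=\pp_{\epsilon^0}.
\]
We use the same notation for sequences of sets. Let $\mu_j=|v_{F_0}^{\epsilon^0}|^2\,d\mm$, and let $\mu$ be the weak-$*$ limit of $\mu_j$. For $H\in\LieA$, put $(e^H\epsilon)_\alpha=e^{\alpha(H)}\epsilon_\alpha$. This does not change $\theta$. Right translation by $\exp(H)$ maps $v_F^\epsilon$ to $e^{i\lambda(H)}v_F^{e^H\epsilon}$, so
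\begin{equation}\label{eq:Equivariance}
\pp_\epsilon(f^H)=\pp_{e^H\epsilon}(f).
\end{equation}

\begin{lemma}\label{lem:Egorov}
There exists $C_0$ such that for all admissible $\epsilon,\epsilon'$ and all bounded sequences $f$ of real functions,
\[
|\pp_\epsilon(f)-\pp_{\epsilon'}(f)|\le C_0\sum_{\alpha\in\Phi}\lim|\epsilon_\alpha-\epsilon'_\alpha|\,\|E_\alpha f\| .
\]
\end{lemma}

\begin{proof}
Fix $\alpha>0$ and let $v=v_{F_0}^\epsilon$, $P=\epsilon_\alpha E_\alpha$, and $Q=\epsilon_{-\alpha}E_{-\alpha}$. Differentiate $v$ with respect to $\log\epsilon_\alpha$, keeping $\epsilon_\alpha\epsilon_{-\alpha}=h$. The result has profile $-(y_\alpha\partial/\partial y_\alpha+\frac12)F_0$. By Lemma \ref{lem:Heisenberg}, it equals $-(2i\xi_\alpha)^{-1}(PQ+QP)v+O(\theta)$. Integration by parts gives
\[
\langle fPQv,v\rangle-\langle fv,QPv\rangle=\langle(Qf)v,Pv\rangle-\langle Qv,(Pf)v\rangle,
\]
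and similarly with $P$ and $Q$ exchanged. Since $\|Pv\|$ and $\|Qv\|$ are bounded, we obtain
\begin{equation}\label{eq:Egorov}
\Bigl|\frac{\partial\langle fv,v\rangle}{\partial\log\epsilon_\alpha}\Bigr|\le C_0\bigl(\|Pf\|+\|Qf\|+\theta\|f\|_\infty\bigr).
\end{equation}
Integrate along the segment from $\log\epsilon$ to $\log\epsilon'$. It has length $O(T)$, and $\log\theta$ is convex on it, so the last term contributes $o(1)$.
\end{proof}

Let $H=H_j\in\LieA$ satisfy $\|H\|=O(T)$. By \eqref{eq:Derivative}, \eqref{eq:Equivariance}, and Lemma \ref{lem:Egorov},
\begin{equation}\label{eq:Invariance}
\pp(f^H)=\pp_\epsilon(f)\quad\text{if $f$ is resolved at an admissible $\epsilon$ and $f^H$ is resolved.}
\end{equation}
In particular, $\mu$ is $A$-invariant. As the sequence $H_j$ is arbitrary, statements of this kind are automatically uniform in $H$.

\begin{lemma}\label{lem:Projection}
For all $K$-invariant $f\in C^\infty(X)$, we have $\mu(f)=\lim\int f|\psi|^2\,d\mm$.
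\end{lemma}

\begin{proof}
We may assume that $f$ is real. Write $n=\bar n\exp(a(n))k(n)$ according to $G=\overline NAK$, and let $\omega(n)=e^{i\lambda(a(n))}$. The map $F\mapsto\iota(\omega F)$ is the compact picture of $\pi_\lambda$, under an identification $L^2(N)\cong L^2(M\backslash K)$ independent of $\lambda$. In this picture $\psi$ is a constant function, and $E\in\LieG$ acts by $\pi_0(E)+ip_E$. Here $p_E(k)=\lambda(\Ad_kE)$, with $\lambda$ extended by zero on the root spaces.

Compress multiplication by $f$ to this representation. The resulting operators commute with $K$, and their commutators with each $E\in\LieG$ are uniformly bounded. Their weak limit therefore commutes with $K$ and with the functions $\lim hp_E$. These functions separate the points of $M\backslash K$, by regularity. Hence the weak limit is a scalar, which must be $\lim\int f|\psi|^2\,d\mm$.

For $h^{1/2}\le t\le1$, let $\tilde v_t=\iota(\omega\,t^{-3}F_0(y/t))$. For $\alpha>0$, we have $p_{E_\alpha-E_{-\alpha}}=0$ and $hp_{E_{-\alpha}}=\xi_\alpha y_\alpha+O(|y|^2)$. So $P=t(E_\alpha-E_{-\alpha})$ and $Q=(h/t)E_{-\alpha}$ act on the profile of $\tilde v_t$ as $D_\alpha$ and $D_{-\alpha}$, up to first order operators with coefficients $O(t)$ in $C^\infty_{\mathrm{loc}}$. The computation leading to \eqref{eq:Egorov} gives $t\partial_t\langle f\tilde v_t,\tilde v_t\rangle=O(t)$. For fixed $t$, the limit of $\langle f\tilde v_t,\tilde v_t\rangle$ is the scalar found above. Letting $t\to0$, the same is true for $t=h^{1/2}$. Finally, $a(n)=O(|y|^2)$, so $\tilde v_{h^{1/2}}=v^{\epsilon^0}_{e^{iq}F_0}+o(1)$ for a real quadratic form $q$. Now apply Lemma \ref{lem:Schur}.
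\end{proof}

Let $m_0$ be the largest number such that $\mu\ge m_0\mm$.

\begin{theorem}\label{thm:Lift}
There exists an absolute constant $c>0$ such that $m_0\ge c$.
\end{theorem}

Theorem \ref{thm:Main} follows from Theorem \ref{thm:Lift} and Lemma \ref{lem:Projection}: we may take $f$ smooth and average it over $K$, and the ultrafilter is arbitrary. The rest of the paper proves Theorem \ref{thm:Lift}. From now on, the letter $C$ denotes absolute constants.

\section{The uncertainty principle}\label{sec:UP}

\subsection{Pinned cutoffs}
We first show that concentration along one root direction forces invariance along the opposite one, at the dual scale.

\begin{definition}[Pinned cutoff]\label{def:Pin}
Let $\epsilon$ be admissible and $\alpha\in\Phi$. A sequence $\chi:X\to[0,1]$ is \emph{$\alpha$-pinned at $\epsilon$} if it is resolved at $\epsilon$ and there is a real function $\phi$ on $\{\chi>0\}$, smooth along $G$-orbits, such that
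\begin{enumerate}
\item $\epsilon_{\alpha'}E_{\alpha'}\phi\to\one_{\alpha'=\alpha}$ uniformly, for all $\alpha'\in\Phi$;
\item $f=\chi\min(1,|\phi|)$ is resolved at some admissible $\epsilon'$ for which $\pp_{\epsilon'}(f)=0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{pro:Pin}
Let $\chi$ be $\alpha$-pinned at $\epsilon$.
\begin{enumerate}
\item For all profiles $F$ and $s\in\R$, right translation by $\exp(s\epsilon_{-\alpha}E_{-\alpha})$ changes $\chi|v_F|^2$ by $o(1)$ in $L^1(X)$.
\item If $\chi'$ is $(-\alpha)$-pinned at $\epsilon$, then $\pp_\epsilon(\chi\chi')=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We claim that for all $F$ and $s$,
\begin{equation}\label{eq:Pin}
\bigl\|\chi^{1/2}\bigl(V_{-\alpha}(s)v_F-e^{is\xi_\alpha\phi}v_F\bigr)\bigr\|\to0 .
\end{equation}
Let $g=\chi e^{-is\xi_\alpha\phi}$ and $\mathcal A=gV_{-\alpha}(s)$. Up to uniformly small errors, translation by $\exp(t\epsilon_{\alpha'}E_{\alpha'})$ multiplies $g$ by $e^{-its\xi_\alpha}$ if $\alpha'=\alpha$, and fixes $g$ otherwise. On wave packets, up to $o(1)$, we have
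\begin{equation}\label{eq:Weyl}
V_\alpha(t)V_{-\alpha}(s)=e^{its\xi_\alpha}V_{-\alpha}(s)V_\alpha(t),
\end{equation}
and the other $V_{\alpha'}(t)$ commute with $V_{-\alpha}(s)$. So Lemma \ref{lem:Schur} applies to $\mathcal A$, and also to $\chi$. Let $b$ be the common value of $\lim\langle\mathcal Av_F,v_F\rangle$ for $\|F\|=1$.

Obtain $\epsilon^{(n)}$ from $\epsilon$ by dividing $\epsilon_\alpha$ by $n$ and multiplying $\epsilon_{-\alpha}$ by $n$. Then $v_{F_0}^{\epsilon^{(n)}}=v_{F_n}^\epsilon$ for a profile $F_n$ of norm $1$ with $\|D_{-\alpha}F_n\|=O(1/n)$. The function $f$ of Definition \ref{def:Pin} satisfies $\lim\epsilon_{\alpha'}\|E_{\alpha'}f\|\le\one_{\alpha'=\alpha}$. Comparing $\epsilon^{(n)}$ with $\epsilon'$ by Lemma \ref{lem:Egorov} gives $\pp_{\epsilon^{(n)}}(f)\le C_0/n$. Testing $\mathcal A$ on $F_n$, we conclude that $b=\pp_\epsilon(\chi)+O(1/n)$, and so $b=\pp_\epsilon(\chi)$. For $\|F\|=1$, the square of the norm in \eqref{eq:Pin} tends to $2\pp_\epsilon(\chi)-2\Re b=0$. This proves \eqref{eq:Pin}, and (1) follows because $\chi$ is resolved at $\epsilon$.

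For (2), let $\phi'$ be the function attached to $\chi'$. Each $V_{\pm\alpha}(s)$ maps wave packets to wave packets, up to $o(1)$. We may thus apply \eqref{eq:Pin} twice. After multiplication by $(\chi\chi')^{1/2}$, both $V_\alpha(t)V_{-\alpha}(s)v_{F_0}$ and $V_{-\alpha}(s)V_\alpha(t)v_{F_0}$ agree with $e^{i\xi_\alpha(s\phi-t\phi')}v_{F_0}$ up to $o(1)$. Choose $s$ and $t$ with $st\lim\xi_\alpha=\pi$. Then \eqref{eq:Weyl} gives $\|(\chi\chi')^{1/2}v_{F_0}\|\to0$.
\end{proof}

\subsection{Markers}
Because of \eqref{eq:Grading}, the uncertainty principle for a long root tolerates functions which vary rapidly in all other directions.

\begin{definition}[Marker]\label{def:Marker}
Let $\gamma$ be a long root. A sequence $\chi:X\to[0,1]$ is a \emph{$\gamma$-marker} if there is a real function $\phi$ on $\{\chi>0\}$, smooth along $G$-orbits, such that
\begin{enumerate}
\item $E_\gamma\chi\to0$ and $E_\gamma\phi\to1$ uniformly;
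\item for some $a<1/4$, all $E_\alpha\chi$ and $E_\alpha\phi$ are uniformly $O(h^{-a})$;
\item $\pp(\chi\min(1,|\phi|))=0$.
\end{enumerate}
\end{definition}

\begin{proposition}[Uncertainty principle]\label{pro:UP}
Let $u$ be the maximum of finitely many $\gamma$-markers and $u'$ be the maximum of finitely many $(-\gamma)$-markers. Then $\pp(u)+\pp(u')\le1$.
\end{proposition}

\begin{proof}
Let $H=TH_\gamma/4$. Then $e^{\gamma(H)}=h^{-1/2}$, and $e^{\alpha(H)}\le h^{-1/4}$ for $\alpha\ne\gamma$. If $\chi$ is a $\gamma$-marker, \eqref{eq:Derivative} and \eqref{eq:Equivariance} show that $\chi^H$ is $\gamma$-pinned at $\epsilon^0$, with the function $\phi^H$ and the width $\epsilon'=e^{-H}\epsilon^0$. Similarly, $(\chi')^{-H}$ is $(-\gamma)$-pinned at $\epsilon^0$ for every $(-\gamma)$-marker $\chi'$. By Proposition \ref{pro:Pin}, we have $\pp(u^H(u')^{-H})=0$. Hence $\pp(u^H)+\pp((u')^{-H})\le1$. Both functions are resolved, so \eqref{eq:Invariance} finishes the proof.
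\end{proof}

\section{Non-concentration in the slow directions}\label{sec:NC}
Let $Z$ be any set provided by Lemma \ref{lem:Tube}. Let $d=d_j\to0$ be any sequence with $d\ge1/T$, and put $\mathcal T=\{|w|<d\}$. Fix
\[
\delta=10^{-4},\qquad\sigma=\tfrac14-\delta .
\]
Call a coordinate $w_\beta$ \emph{large} if $|w_\beta|\ge h^\sigma$. Let $\mathcal D$ be the set of points of $\mathcal T$ with at most one large coordinate. On this set we will not have enough markers. The goal of this section is to bound its mass in terms of $m_0$.

\subsection{The distribution of exponents}
As in the theory of two-microlocal measures (see for example \cite{AM14}), we record how the mass approaches $Z$. Let $r_\beta=\min(\log|w_\beta|/\log h,\frac12)$, and let $\nn$ be the limit of the images of $\mu_j|_{\mathcal T}$ under $(r_\beta)_\beta$. It is a measure on $[0,\frac12]^6$ of mass at most $1$. A \emph{box} is a set $\{a_\beta\le r_\beta\le b_\beta\text{ for all }\beta\}$, where $0\le a_\beta<\frac12$, and either $b_\beta<\frac12$ or $b_\beta=\infty$.

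\begin{lemma}\label{lem:Transport}
Let $\mathcal B$ be a box and $H\in\LieA$. Suppose that $a_\beta+\beta(H)>0$ for all $\beta$, and that $b_\beta+\beta(H)<\frac12$ whenever $b_\beta$ is finite. Then
\[
\nn(\mathcal B)\le\nn\bigl\{\min(a_\beta+\beta(H),\tfrac12)\le r_\beta\le b_\beta+\beta(H)\text{ for all }\beta\bigr\}.
\]
\end{lemma}

\begin{proof}
First assume that $a_\beta+\beta(H)<\frac12$ for all $\beta$. For small $\tau>0$, let
\[
g=\prod_\beta\kappa\Bigl(\frac{w_\beta}{\min(d,h^{a_\beta-\tau})}\Bigr)\prod_{b_\beta<\infty}(1-\kappa)\Bigl(\frac{w_\beta}{h^{b_\beta+\tau}}\Bigr).
\]
By \eqref{eq:wFlow}, $g^{TH}$ is supported at points of $\mathcal T$ whose exponents are within $2\tau$ of the translated box. Both $g$ and $g^{TH}$ are resolved. So $\nn(\mathcal B)\le\pp(g)=\pp(g^{TH})$, and we let $\tau\to0$. In general, divide $H$ into equal steps of norm less than $\tau$, replace $a_\beta$ by $\min(a_\beta,\frac12-\tau)$ before each step, and again let $\tau\to0$.
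\end{proof}

We refer to Lemma \ref{lem:Transport} as \emph{transport by $H$}. It shows that a definite part of the mass outside $\mathcal D$ is relatively far from $Z$.

\begin{lemma}\label{lem:Shell}
We have $\pp(\mathcal T\setminus\mathcal D)\le C\,\pp\{h^{\delta/4}\le|w|<d\}$.
\end{lemma}

\begin{proof}
Let $\tau=\delta/10$. The left hand side is at most $\nn\{\min r\le\sigma\}$. This set is covered by $\{\min r\le2\tau\}$ and at most $C$ boxes $\{r_\beta\le q+\tau,\ \min r\ge q\}$ with $2\tau\le q\le\sigma$. Transport by $(\tau-q)H_\beta/2$ takes such a box into $\{\min r\le2\tau\}$. Finally, $2\tau<\delta/4$.
\end{proof}

The next lemma is a form of the principle that a quantum state cannot stay on a normally hyperbolic invariant set (cf.\ \cite{CP94,NZ15}).

\begin{lemma}\label{lem:NoTrapping}
For all short $\beta$ and $0<\tau\le0.01$, we have
\[
\nn\bigl\{r_\beta\ge\tfrac12-\tau,\ r_{-\beta}\ge\tfrac12-\tau,\ \min r\ge0.1\bigr\}\le50\tau .
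\]
\end{lemma}

\begin{proof}
Let $b<\frac12$. The transports of the box $\{\frac12-\tau\le r_\beta\le b,\ \min r\ge0.1\}$ by $-k\tau H_\beta$, for integers $0\le k\le0.04/\tau$, are disjoint. So the box has mass at most $25\tau$, and the same holds for $-\beta$. It remains to show that $\mathcal N=\{r_\beta=r_{-\beta}=\frac12,\ \min r\ge0.1\}$ is $\nn$-null.

Let $\Lambda=h^{-1/n}$ and $\phi=h^{-1/2}w_\beta$, and put
\[
\chi=\kappa\Bigl(\frac{w_\beta}{\Lambda h^{1/2}}\Bigr)\kappa\Bigl(\frac{w_{-\beta}}{\Lambda h^{1/2}}\Bigr)\prod_{\beta'}\kappa\Bigl(\frac{w_{\beta'}}{h^{0.09}}\Bigr).
\]
Letting $n\to\infty$ slowly, we have $\pp(\chi^2)\ge\nn(\mathcal N)$, $\Lambda\to\infty$, and $\Lambda=h^{-o(1)}$. We claim that $\chi$ is $\beta$-pinned at $\epsilon^0$. By symmetry it is then $(-\beta)$-pinned too, and Proposition \ref{pro:Pin} gives $\pp(\chi^2)=0$.

By \eqref{eq:wDerivative}, $\chi$ is resolved and $h^{1/2}E_\alpha\phi=\one_{\alpha=\beta}+O(h^{0.09})$ on its support. Let $\epsilon'_{\pm\beta}=h^{1/2}\Lambda^{\mp1/2}$, and $\epsilon'_\alpha=h^{1/2}$ otherwise. Then $f=\chi\min(1,|\phi|)$ is resolved at $\epsilon'$. For fixed $t>0$, we have $f\le2t+g$, where
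\[
g=(1-\kappa)\Bigl(\frac\phi t\Bigr)\kappa\Bigl(\frac\phi{2\Lambda}\Bigr)\prod_{\beta'}\kappa\Bigl(\frac{w_{\beta'}}{2h^{0.09}}\Bigr).
\]
Here $\|E_\beta g\|=O(h^{-1/2})$, and $\|E_\alpha g\|=O(h^{-0.41})$ for $\alpha\ne\beta$. Thus $g$ is resolved at $\epsilon'$. Since $\|H_\beta\|=3$, the functions $g^{-sTH_\beta}$ with $0<s<0.01$ are resolved. By \eqref{eq:Invariance}, each of them has $\pp$-mass $\pp_{\epsilon'}(g)$. They are supported where $r_\beta=\frac12-2s+o(1)$, so any finite number of them have disjoint supports. Hence $\pp_{\epsilon'}(g)=0$. As $t$ is arbitrary, $\pp_{\epsilon'}(f)=0$, which proves the claim.
\end{proof}

\subsection{Non-concentration}
Let $\mathcal E$ be the set defined by
\[
h^{4\delta}\le|w_2|\le h^\delta,\qquad|w_\beta|\le h^{0.06}\ \ (\beta\ne\beta_2),\qquad|w_{-2}|,\ |w_1w_{-1}|\le h^{1/2-5\delta}.
\]

\begin{lemma}\label{lem:Haar}
We have $\pp(\mathcal E)\le m_0$.
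\end{lemma}

\begin{proof}
Let $\gamma=\gamma_{12}$. We construct a cutoff which equals $1$ on $\mathcal E$ and is pinned both for $\gamma$ and for the short root $-\beta_2$. Let $I=w_1w_{-1}+w_2w_{-2}$. By \eqref{eq:wDerivative} and \eqref{eq:Killing}, we have $E_\alpha I=O(|w|)$ for all $\alpha$, and
\begin{equation}\label{eq:I}
E_\gamma I=0,\qquad E_{\gamma_{32}}I=\pm w_2w_{-3},\qquad E_{-\beta_2}I=w_2+O(|w|^2).
\end{equation}
Put
\[
\chi_0=\kappa\Bigl(\frac{w_2}{h^\delta}\Bigr)(1-\kappa)\Bigl(\frac{2w_2}{h^{4\delta}}\Bigr)\kappa\Bigl(\frac{w_{-3}}{h^{0.06}}\Bigr)\prod_{\beta\ne\beta_2}\kappa\Bigl(\frac{w_\beta}{h^{6\delta}}\Bigr).
\]
On its support, $|w|=|w_2|\ge h^{4\delta}/2$. We have $\|E_\alpha\chi_0\|=O(h^{-0.06})$ for all $\alpha$. Since $E_\gamma w_{-3}=0$, we also have $\|E_\gamma\chi_0\|=O(h^{-6\delta})$. For a parameter $\varsigma\in(0.005,0.01)$, define
\[
\phi_1=\pm h^{-\varsigma}\frac{w_1}{w_2},\qquad\phi_2=h^{\varsigma-1/2}\frac I{w_2},\qquad\chi=\chi_0\,\kappa(\phi_1/T)\,\kappa(\phi_2/T),
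\]
with the sign for which $E_\gamma\phi_1=h^{-\varsigma}$. On $\mathcal E$, both $\phi_i$ tend to $0$, so $\chi=1$ there.

Consider the limiting distributions of $\log|w_1/w_2|/\log h$ and $\log|I/w_2|/\log h$ under $\chi_0\mu_j$, as measures on $[-\infty,\infty]$. Choose $\varsigma$ so that they have no atom at $\varsigma$ and at $\frac12-\varsigma$, respectively. Then $\{1/T\le|\phi_i|\le2T\}$ has limiting $\chi_0\mu_j$-mass zero. Hence
\begin{equation}\label{eq:Thin}
\pp(\chi\min(1,|\phi_i|))=0\qquad\text{for }i\in\{1,2\}.
\end{equation}

Define the width $\epsilon_\alpha=h^{t_\alpha}$ by
\[
t_\gamma=\varsigma,\qquad t_{-\beta_2}=\tfrac12-\varsigma,\qquad t_{\gamma_{32}}=\tfrac12-5\varsigma,
\]
by $t_{-\alpha}=1-t_\alpha$, and by $t_\alpha=\frac12$ for the remaining six roots. The triples with sum zero which contain $\gamma$ are $\{\gamma,-\beta_1,\beta_2\}$ and $\{\gamma,-\gamma_{13},-\gamma_{32}\}$. Their exponents add up to $1+2\varsigma$ and $1+6\varsigma$. All $\alpha\ne\gamma$ have $t_\alpha\ge0.45$. So $\epsilon$ is admissible, and $\chi_0$ is resolved at $\epsilon$.

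On the support of $\chi$, we have
\[
E_\alpha\phi_1=O(h^{-\varsigma-4\delta}),\qquad E_\alpha\phi_2=h^{\varsigma-1/2}\frac{E_\alpha I}{w_2}+O(Th^{-4\delta}).
\]
The first formula gives $\epsilon_\alpha E_\alpha\phi_1\to\one_{\alpha=\gamma}$. In the second, $E_\alpha I/w_2$ is bounded, so $\epsilon_\alpha E_\alpha\phi_2\to0$ whenever $t_\alpha>\frac12-\varsigma$. The three remaining roots are covered by \eqref{eq:I}. Up to $o(1)$, the quantity $\epsilon_\alpha E_\alpha\phi_2$ equals $0$ for $\gamma$, equals $\pm h^{-4\varsigma}w_{-3}=O(h^{0.02})$ for $\gamma_{32}$, and equals $1$ for $-\beta_2$. It follows that $\chi$ is resolved at $\epsilon$. The same formulas show that $\chi$ and $\chi\min(1,|\phi_i|)$ are resolved at $\epsilon^0$. By \eqref{eq:Thin}, $\chi$ is both $\gamma$-pinned and $(-\beta_2)$-pinned at $\epsilon$.

We now move to the time at which the dual scales have size $1$. Define $H\in\LieA$ by
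\[
\beta_1(H)=\tfrac12-2\varsigma,\qquad\beta_2(H)=-\tfrac12-\varsigma,\qquad\beta_3(H)=3\varsigma .
\]
Then $\gamma(H)=1-\varsigma$, $\gamma_{13}(H)=\frac12-5\varsigma$, and $\gamma_{32}(H)=\frac12+4\varsigma$. So $t_\alpha+\alpha(H)$ vanishes for $\alpha\in\{-\gamma,\beta_2\}$ and is positive for the other ten roots. Obtain $\epsilon^{(n)}$ from $\epsilon$ by dividing $\epsilon_{-\gamma}$ and $\epsilon_{\beta_2}$ by $n$, and multiplying the opposite widths by $n$. This amounts to a change of profile. Define a measure $\nu_n$ on $X$ by
\[
\nu_n(f)=\pp_{\epsilon^{(n)}}(\chi f^{-TH})\qquad\text{for }f\in C(X).
\]
Its mass is $\pp(\chi)$ by Lemma \ref{lem:Egorov}. For $\alpha\in\{-\gamma,\beta_2\}$, we have
\[
\exp(s\epsilon_\alpha E_\alpha)\exp(TH)=\exp(TH)\exp(sE_\alpha).
\]
By Proposition \ref{pro:Pin}, $\nu_n$ is thus invariant under $U_{-\gamma}$ and $U_{\beta_2}$. Each entry of $e^{-TH}\epsilon^{(n)}$ either tends to $0$ or equals $1/n$. By \eqref{eq:Equivariance} and Lemma \ref{lem:Egorov}, we get $\nu_n(f)\le\mu(f)+O(1/n)$ for every smooth $f\ge0$.

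Take a weak-$*$ limit of the $\nu_n$, average it over growing balls in $A$, and take a limit again. We obtain a measure $\nu\le\mu$ of mass $\pp(\chi)\ge\pp(\mathcal E)$ which is invariant under $A$, $U_{-\gamma}$, and $U_{\beta_2}$. By the Mautner phenomenon, almost all of its $A$-ergodic components are invariant under these two root subgroups. By Lemma \ref{lem:Dichotomy}, $\nu$ is a multiple of $\mm$.
\end{proof}

\begin{proposition}[Non-concentration]\label{pro:NC}
We have $\pp(\mathcal D)\le C\sqrt{m_0}$.
\end{proposition}

\begin{proof}
By symmetry, it suffices to bound the $\nn$-mass of the box $\{r_\beta\ge\sigma\text{ for all }\beta\ne\beta_3\}$. Transport it by the element on which $(\beta_1,\beta_2,\beta_3)$ takes the values $(-\frac1{16},-\frac1{16},\frac18)$. We get a box $\mathcal B=\{r_\beta\ge a_\beta\}$ where, writing $a_k=a_{\beta_k}$,
\begin{equation}\label{eq:Box}
a_{\pm3}\ge\tfrac18-\delta,\qquad a_{\pm1},a_{\pm2}\in[0.18,0.32],\qquad a_1+a_{-1}=a_2+a_{-2}=\tfrac12-2\delta .
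\end{equation}
Let $0<\tau\le\delta$. By Lemma \ref{lem:NoTrapping}, the part of $\mathcal B$ where all of $r_{\pm1},r_{\pm2}$ are at least $\frac12-2\tau$ has mass at most $100\tau$. Divide the rest into four parts, according to which of these exponents is the smallest. The stabilizer of $\{\pm\beta_3\}$ in the Weyl group preserves the conditions \eqref{eq:Box} and permutes the four cases transitively. So we may assume that $r_2$ is the smallest. This part is covered by at most $1/\tau$ boxes
\[
\mathcal B_q=\mathcal B\cap\{q\le r_2\le q+\tau,\ r_{-1}\ge q\},\qquad a_2\le q\le\tfrac12-2\tau .
\]
Transport $\mathcal B_q$ by the element $H$ with $\beta_2(H)=2\delta-q$ and $\beta_3(H)=\frac1{16}$, so that $\beta_1(H)=q-2\delta-\frac1{16}$. By \eqref{eq:Box}, the resulting set satisfies
\[
2\delta\le r_2\le3\delta,\quad r_\beta\ge\tfrac1{16}-\delta\ \ (\beta\ne\beta_2),\quad r_{-2}\ge\tfrac12-4\delta,\quad r_1+r_{-1}\ge\tfrac12-2\delta .
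\]
Points whose exponents are close to this set belong to $\mathcal E$. So $\nn(\mathcal B_q)\le m_0$ by Lemma \ref{lem:Haar}. Altogether, $\pp(\mathcal D)\le C(\tau+m_0/\tau)$. Take $\tau=\delta\sqrt{m_0}$, or let $\tau\to0$ if $m_0=0$.
\end{proof}

\section{Construction of markers}\label{sec:Markers}
Fix $\eta>0$. In the $A$-ergodic decomposition of $\mu$, the components equal to $\mm$ have total weight at most $m_0$. Let $\mu'$ be the contribution of the other $L$-invariant components, and $\mu''$ that of the components which are not $L$-invariant. Fix $Z$, $Z^\circ$, and $d_0$ provided by Lemma \ref{lem:Tube} for $\mu'$ and $\eta$. We first construct markers for $\mu''$, choosing the sequence $d$ of \S\ref{sec:NC} at the same time.

\begin{lemma}\label{lem:LeafMarkers}
There exist a sequence $d\to0$ with $d\ge1/T$, a sequence of sets $\mathcal O\subset X$, and a $\gamma$-marker $\chi_\gamma$ for each long root $\gamma$, such that $\sum_\gamma\chi_\gamma\ge4$ on $\mathcal O$ and
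\[
\pp(\mathcal O\cup\mathcal T)\ge1-m_0-2\eta .
\]
\end{lemma}

\begin{proof}
The leafwise measures of $\mu$ along $U_\gamma$ agree almost everywhere with those of its ergodic components \cite[\S7]{EL10}. Hence there are a $\mu$-conull set $X'$ and Borel sets $X_\gamma\subset X'$, carrying the components $\nu$ with $\gamma\notin S(\nu)$, such that $xU_\gamma\cap X'=\{x\}$ for all $x\in X_\gamma$. By Lemma \ref{lem:Dichotomy}, we can choose compact sets $Q_\gamma\subset X_\gamma$ so that the set $Q$ of points lying in at least four of them has $\mu''(X\setminus Q)<\eta$.

Fix $\gamma$ and $n\in\mathbb N$, and write $Q_\gamma(t)=Q_\gamma\exp([-t,t]E_\gamma)$. Since $X$ is compact, $U_\gamma$ acts freely. So $x\exp(sE_\gamma)\mapsto s$, for $x\in Q_\gamma$, is a well defined continuous function on $Q_\gamma(3n)$. Approximate it there within $1/(4n)$ by a smooth function on $X$, and let $\phi$ be the average of that function over $\exp([-\frac12,\frac12]E_\gamma)$. Then $|\phi|<1/n$ on $Q_\gamma$, and $|E_\gamma\phi-1|<1/n$ on an open set $W\supset Q_\gamma(2n)$. As $Q_\gamma(2n)\setminus Q_\gamma$ is $\mu$-null, we may assume that $\mu(W\setminus Q_\gamma)<1/n$.

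Take a smooth function $X\to[0,1]$ which equals $1$ near $Q_\gamma(n)$ and is supported in a sufficiently small neighborhood of that set. Let $\chi_\gamma$ be its average over $\exp([-n,n]E_\gamma)$. Then $\chi_\gamma$ equals $1$ near $Q_\gamma$, is supported in $W$, and satisfies $|E_\gamma\chi_\gamma|\le1/n$ and $\mu(\chi_\gamma\min(1,|\phi|))\le2/n$.

Let $\mathcal O\supset Q$ be the interior of $\{\sum_\gamma\chi_\gamma\ge4\}$ and let $d=1/n$. For large $n$, the set $\mathcal O\cup Z^\circ\exp\{|w|<d\}$ is open and has $\mu$-measure at least $1-m_0-2\eta$. Its $\pp$-mass is at least as large. Now let $n\to\infty$ slowly, so that in addition $n\le T$ and the $C^1$ norms of all these functions are at most $T$.
\end{proof}

Fix $d$, $\mathcal O$, and $\chi_\gamma$ provided by Lemma \ref{lem:LeafMarkers}. Near $Z$, markers come from the shearing of the normal coordinates.

\begin{lemma}\label{lem:TubeMarkers}
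For each long root $\gamma$, there exists a maximum $u_\gamma$ of two $\gamma$-markers with the following properties.
\begin{enumerate}
\item The derivatives in Definition \ref{def:Marker}(2) are $O(Th^{-\sigma})$.
\item We have $u_\gamma=1$ at every point where $|w|\le2d$ and, for some short $\beta$ with $\beta(H_\gamma)=1$, the coordinate $w_{\beta-\gamma}$ is large and $|w_\beta|\le|w_{\beta-\gamma}|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct one marker for each of the two short roots $\beta$ with $\beta(H_\gamma)=1$. Let $\Lambda=\log(1/d)$. Let $\phi=\pm w_\beta/w_{\beta-\gamma}$, with the sign for which $E_\gamma\phi=1$, and put
\[
\chi=\kappa\Bigl(\frac\phi\Lambda\Bigr)(1-\kappa)\Bigl(\frac{2w_{\beta-\gamma}}{h^\sigma}\Bigr)\prod_{\beta'(H_\gamma)\le0}\kappa\Bigl(\frac{w_{\beta'}}{2d}\Bigr)\prod_{\beta'(H_\gamma)=1}\kappa\Bigl(\frac{w_{\beta'}}{\Lambda d}\Bigr).
\]
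By \eqref{eq:wDerivative}, we have $E_\gamma\chi=O(1/\Lambda)$, and (1) and (2) hold. It remains to verify Definition \ref{def:Marker}(3).

For fixed $t>0$, we have $\chi\min(1,|\phi|)\le2t+g$, where $g=\chi\cdot(1-\kappa)(\phi/t)$. For fixed $k\in\mathbb N$, the function $g^{k\log(\Lambda)H_\gamma}$ is resolved. By \eqref{eq:wFlow}, it is supported where $|w|\le4\Lambda^{k+1}d=o(1)$ and $t\le\Lambda^{2k}|\phi|\le2\Lambda$. Any finite number of these supports are disjoint, and each of the functions has mass $\pp(g)$ by \eqref{eq:Invariance}. So $\pp(g)=0$, and we let $t\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:Lift}}\label{sec:Proof}

\subsection{Counting markers}
Let $\mathcal G$ be the set of points of $\mathcal T$ which have two large coordinates $w_\beta,w_{\beta'}$ with $\beta'\ne\pm\beta$. Put $\varepsilon=\pp(X\setminus\mathcal G)$. For each long $\gamma$, at least one of $\beta,\beta'$ does not vanish on $H_\gamma$. By Lemma \ref{lem:TubeMarkers},
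\begin{equation}\label{eq:Good}
\max(u_\gamma,u_{-\gamma})=1\qquad\text{on }\mathcal G .
\end{equation}

\begin{lemma}\label{lem:Count}
We have $\varepsilon\le C\sqrt{m_0}+8\eta$.
\end{lemma}

\begin{proof}
Let $\Sigma=\sum_\gamma\max(u_\gamma,\chi_\gamma)$, summed over the six long roots. By Proposition \ref{pro:UP}, $\pp(\Sigma)\le3$. On $\mathcal F=\mathcal T\setminus(\mathcal D\cup\mathcal G)$, the large coordinates are exactly $w_k$ and $w_{-k}$ for some $k\in\{1,2,3\}$. There, $u_{\gamma_{lk}}=u_{\gamma_{kl}}=1$ for both $l\ne k$. So $\Sigma\ge4$ on $\mathcal O\cup\mathcal F$, and $\Sigma\ge3$ on $(\mathcal O\cup\mathcal T)\setminus\mathcal D$. The complement of the last set has mass at most $\varepsilon'=m_0+2\eta+\pp(\mathcal D)$. Hence $3\ge3(1-\varepsilon')+\pp(\mathcal O\cup\mathcal F)$, and so $\varepsilon\le\varepsilon'+\pp(\mathcal O\cup\mathcal F)\le4\varepsilon'$. Now apply Proposition \ref{pro:NC}.
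\end{proof}

It remains to bound $\varepsilon$ from below. Let $R=\delta T/3$ and $\zeta=1-\kappa(|w|/d)$. For each long $\gamma$, let $H'_\gamma$ be either element of $\ker\gamma$ of norm $3/2$. Define
\[
B_\gamma=\zeta+u_\gamma u_{-\gamma}+\frac1{2R}\int_{-R}^R\bigl|u_\gamma-u_\gamma^{sH'_\gamma}\bigr|\,ds,\qquad B=\sum_\gamma B_\gamma .
\]

\begin{lemma}\label{lem:B}
We have $\pp(B)\le24\varepsilon$.
\end{lemma}

\begin{proof}
Write $u=u_\gamma$ and $u'=u_{-\gamma}$. Clearly $\pp(\zeta)\le\varepsilon$. By \eqref{eq:Good}, we have $u+u'\ge\one_{\mathcal G}+uu'$. So $\pp(u)+\pp(u')\ge1-\varepsilon$, and $\pp(uu')\le\varepsilon$ by Proposition \ref{pro:UP}.

Let $H=H_j\in\ker\gamma$ with $\|H\|\le\delta T/2$. Translation by $H$ commutes with $E_\gamma$ and multiplies the other derivatives by at most $h^{-\delta/2}$. Since $\sigma+\delta/2<1/4$, Lemma \ref{lem:TubeMarkers} and \eqref{eq:Invariance} show that $u^H$ is again a maximum of $\gamma$-markers, and that $\pp(u^H)=\pp(u)$. Proposition \ref{pro:UP} gives
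\[
\pp(\max(u,u^H))\le1-\pp(u')\le\pp(u)+\varepsilon .
\]
Hence $\pp(|u-u^H|)\le2\varepsilon$. This is uniform in $H$, so $\pp(B_\gamma)\le4\varepsilon$.
\end{proof}

\subsection{Leaving the tube}
Let $\LieA(t)=\{H\in\LieA:\|H\|\le t\}$, and fix a Lebesgue measure on $\LieA$. The next lemma is purely geometric.

\begin{lemma}\label{lem:Wall}
There exists an absolute constant $c_0>0$ such that the following holds for all $j$ in a member of the ultrafilter. If $|w(x)|=d_0e^{-\ell}$ with $0<\ell\le R$, then
\[
\int_{\LieA(4\ell)}B^H(x)\,dH\ge c_0\ell^2 .
\]
\end{lemma}

\begin{proof}
After relabeling, $|w(x)|=|w_1(x)|$. Let $\gamma=\gamma_{12}$. Choose the sign of $H'=H'_\gamma$, which does not affect $B_\gamma$, so that $\beta_1(H')=\beta_2(H')=\frac12$ and $\beta_3(H')=-1$. Put $x_{t,s}=x\exp(-tH_\gamma/2-sH')$. By \eqref{eq:wFlow}, passing from $x$ to $x_{t,s}$ multiplies
\[
w_{\pm1}\text{ by }e^{\pm(t+s)/2},\qquad w_{\mp2}\text{ by }e^{\pm(t-s)/2},\qquad w_{\pm3}\text{ by }e^{\mp s},
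\]
as long as the result has norm at most $2d_0$. Let $w_+=\max(|w_1|,|w_{-2}|)$ and $w_-=\max(|w_2|,|w_{-1}|)$. Call a point \emph{outgoing} if $|w|<d_0$ and $w_+>w_-$ there. Note that $d_0e^{-\ell}\ge h^\sigma$.

First let $1.4\ell\le t\le1.6\ell$ and $0\le s\le0.1\ell$. Then $x_{t,s}$ is outgoing and has $w_+\ge d_0e^{-\ell}$. By Lemma \ref{lem:TubeMarkers},
\begin{equation}\label{eq:Inside}
\zeta=1\quad\text{or}\quad u_{-\gamma}=1\qquad\text{at }x_{t,s}.
\end{equation}

Next let $0.6\ell\le s\le0.7\ell$, and follow the path $t\mapsto x_{t,s}$. At the time $t_0=2\ell-s\in[1.3\ell,1.4\ell]$, it has $|w|=|w_1|=d_0$. Let $(t',t'')$ be a maximal interval after $t_0$ on which $|w|<d_0$. On it, $w_{\pm3}$ are constant and $w_+$ is nondecreasing. So $w_-=d_0e^{-(t-t')/2}$. If $w_+=0$, the path is never outgoing on this interval. Otherwise $w_+=d_0e^{-(t''-t)/2}$, and the path is outgoing exactly on the second half of the interval. Consequently, the outgoing times fill at most half of $[t_0,1.6\ell]$, and so have measure at most $0.15\ell$. This leaves a set of $t\in[1.4\ell,1.6\ell]$ of measure at least $0.05\ell$ for which $x_{t,s}$ is not outgoing. If such a point has $|w|<d_0$, then it has $w_-\ge\max(w_+,d_0e^{-\ell})$. So for these $(t,s)$,
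\begin{equation}\label{eq:Outside}
\zeta=1\quad\text{or}\quad u_\gamma=1\qquad\text{at }x_{t,s}.
\end{equation}

Pair each such point $y=x_{t,s}$ with $y'=x_{t,s-0.6\ell}$. We claim that $B_\gamma(y)+B_\gamma(y')\ge\frac12$. This is clear if $\zeta=1$ at either point. Otherwise $u_\gamma(y)=1$ and $u_{-\gamma}(y')=1$, by \eqref{eq:Inside} and \eqref{eq:Outside}. The two segments over which we average in $B_\gamma(y)$ and $B_\gamma(y')$ overlap in length at least $R$. The triangle inequality on this overlap gives
\[
B_\gamma(y)+B_\gamma(y')\ge u_\gamma(y')+\tfrac12\bigl(1-u_\gamma(y')\bigr)\ge\tfrac12 .
\]
The parameters $(t,s)$ of the points $y$ form a set of area at least $\ell^2/200$, and all the elements $tH_\gamma/2+sH'$ that we used lie in $\LieA(4\ell)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lift}]
We use Calder\'on's transference argument \cite{Cal68}. Let
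\[
g=\kappa(|w|/d)\cdot(1-\kappa)(2h^{-\delta/4}|w|).
\]
Lemma \ref{lem:Wall} applies to all points where $g>0$. Fix $x\in X$. Every $H\in\LieA(R)$ with $g^H(x)>0$ is then the center of a ball of radius at most $4R$ on which the function $H_1\mapsto B^{H_1}(x)$ has average at least $1/C$. The Hardy--Littlewood maximal inequality on $\LieA$ gives
\[
\int_{\LieA(R)}g^H(x)\,dH\le C\int_{\LieA(5R)}B^H(x)\,dH .
\]
For $\|H\|\le5R$, the derivatives of $g^H$ and $B^H$ are $O(h^{-1/3})$, so \eqref{eq:Invariance} applies uniformly in $H$. Integrating against $\mu_j$, dividing by $R^2$, and taking the limit, we get $\pp(g)\le C\pp(B)$. By Lemmas \ref{lem:Shell} and \ref{lem:B},
\[
1-\varepsilon=\pp(\mathcal G)\le\pp(\mathcal T\setminus\mathcal D)\le C\pp(g)\le C\varepsilon .
\]
Thus $\varepsilon\ge c_1$ for an absolute constant $c_1>0$. Lemma \ref{lem:Count} now gives $c_1\le C\sqrt{m_0}+8\eta$. Since $\eta>0$ is arbitrary, $m_0\ge(c_1/C)^2$.
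\end{proof}

\end{document}
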